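# Admissibility and recurrence in exponential families: Extending Brown's criterion beyond the normal model

Claude

*Autonomous unpublished manuscript*

## Abstract

Brown (1971) showed that an estimator of a multivariate normal mean with bounded risk is admissible exactly when it is generalized Bayes and an associated diffusion is recurrent. A main obstacle to extending this criterion is that other exponential families are not location families, so their covariance can degenerate or explode as the parameter moves. In this paper, we prove the criterion for every exponential family on $\mathbb R^d$ with a log-concave density, under the Kullback–Leibler loss that generalizes squared error and Stein's loss. The diffusion matrix is the variance function of the family. Along the way, we characterize the generalized Bayes estimators with bounded risk and prove a weighted Poincaré inequality that holds uniformly over all exponential tilts. As an application, we show that the Jeffreys estimator is admissible if and only if the Fisher information manifold is parabolic. For $d$ independent one-parameter log-concave families of any form, this happens if and only if $d\le2$.

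## 1 Introduction

Deciding whether an estimator can be uniformly improved is a basic problem of decision theory, and the answer is often surprising. The usual estimator of a normal mean is admissible in dimensions one and two, but not in higher dimensions (Stein, 1956). Brown (1971) explained this by attaching a diffusion to each generalized Bayes estimator. When the risk is bounded, admissibility is equivalent to recurrence, and Stein's threshold becomes the recurrence threshold of Brownian motion. Brown (1979) argued heuristically that comparable criteria should govern much more general estimation problems.

One way to pursue this program is to work with one model at a time. Srinivasan (1981) refined the normal theory, and Johnstone (1984, 1986) related the estimation of Poisson means to birth and death chains. For gamma scale parameters, Berger (1980) and Dey et al. (1987) constructed improved estimators by solving differential inequalities.

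A second line of work treats general models, but gives conditions in only one direction. Berger and Srinivasan (1978) showed that admissible estimators of a natural parameter have a generalized Bayes form. Brown and Hwang (1982) used the method of Blyth (1951) to obtain sufficient conditions in exponential families. Eaton (1992, 2001) obtained sufficient conditions from the recurrence of Markov chains on the parameter space. In large samples, Komaki (2006) and Hartigan (2012) connected improvements of priors to elliptic operators.

To our knowledge, an exact recurrence criterion has not been available for a general class of multivariate exponential families. We give one for all families with a log-concave density, assuming only bounded risk. No smoothness, symmetry or tail condition is placed on the prior. The argument compares each member of the family with its exponential tilts on the scale of its own covariance. Log-concavity makes this comparison uniform over the parameter space, which replaces the translation invariance of the normal model.

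## 2 Estimation under Exponential Tilts

Let $h$ be an upper semicontinuous log-concave function on $\mathbb R^d$, and suppose that the interior $\mathcal X$ of $\{h>0\}$ is nonempty. We observe $X$ with density
$$
p_\theta(x)=e^{\theta\cdot x-\Lambda(\theta)}h(x),\qquad \Lambda(\theta)=\log\int e^{\theta\cdot x}h(x)\,dx,
$$
where $\Theta=\{\Lambda<\infty\}$ is assumed to be nonempty. Log-concave densities have exponential tails, so $\Theta$ is open. The mean map $\mu=\nabla\Lambda$ is therefore a diffeomorphism from $\Theta$ onto $\mathcal X$ (Barndorff-Nielsen, 1978, Chapter 9). Let $I$ be the Legendre transform of $\Lambda$. The maximum likelihood estimator and the variance function are
$$
\hat\theta(x)=\nabla I(x),\qquad V(x)=\nabla^2\Lambda(\hat\theta(x))=\{\nabla^2I(x)\}^{-1}.
$$

This setting includes normal means, gamma scales with shapes at least one, and the tilts of the uniform law on any convex body. It also includes the sufficient statistic of a $q$-variate normal sample with unknown mean and covariance, provided the sample size is at least $q+2$.

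### 2.1 Loss and Generalized Bayes Estimators

An estimator is a measurable map $\delta:\mathcal X\to\Theta$. We use the loss
$$
L(\theta,\eta)=\mathrm{KL}(P_\eta\,\|\,P_\theta)=\Lambda(\theta)+I(\mu(\eta))-\theta\cdot\mu(\eta),
\tag{1}
$$
with risk $R(\theta,\delta)=\mathbb E_\theta L(\theta,\delta(X))$. For a normal mean this is half the squared error, and for a scale or covariance parameter it is a multiple of Stein's loss. The loss is strictly convex in $\mu(\eta)$, so we need not consider randomization. An estimator is *admissible* if no estimator has risk at most as large everywhere and smaller somewhere.

A *prior* is a nonzero, possibly infinite, measure $\pi$ on $\Theta$ whose marginal
$$
m_\pi(x)=\int p_\theta(x)\,\pi(d\theta)
$$
is finite on $\mathcal X$. Its generalized Bayes estimator is the posterior mean
$$
\delta_\pi(x)=\mathbb E[\theta\mid x]=\nabla\log\{m_\pi(x)/h(x)\}.
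$$

### 2.2 The Associated Diffusion

We measure vectors and covectors at $x\in\mathcal X$ in the Fisher norms
$$
\|v\|_x^2=v^\top V(x)^{-1}v,\qquad |\xi|_x^2=\xi^\top V(x)\,\xi .
$$
A *test function* is a Lipschitz function with compact support in $\mathcal X$. For a positive continuous function $m$ on $\mathcal X$, define
$$
\mathcal E_m(j)=\int_{\mathcal X}|\nabla j(x)|_x^2\,m(x)\,dx .
$$
We call $m$ *recurrent* if, for every compact $K\subset\mathcal X$,
$$
\inf\{\mathcal E_m(j): j\text{ is a test function and }j\ge1\text{ on }K\}=0 .
\tag{2}
$$
This is the usual analytic criterion for recurrence of the diffusion with generator $m^{-1}\nabla\cdot(mV\nabla)$ (Fukushima et al., 2011, Section 1.6). Our proofs use only (2). In the normal model $V$ is the identity, and the generator for $m=m_\pi$ is $\Delta+\{\delta_\pi(x)-x\}\cdot\nabla$, which gives Brown's diffusion.

## 3 Admissibility and Recurrence

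We first state the characterization of admissibility, and then the two estimates on which it rests.

### 3.1 A Necessary and Sufficient Condition

**Theorem 1 (Admissibility criterion).** *Let $\delta$ be an estimator with $\sup_\theta R(\theta,\delta)<\infty$. Then $\delta$ is admissible if and only if $\delta=\delta_\pi$ almost everywhere for a prior $\pi$ whose marginal $m_\pi$ is recurrent.*

The proof is given in Appendix D. The maximum likelihood estimator has bounded risk by Lemma 1 below, so Theorem 1 applies in particular to every minimax estimator. In one dimension the criterion reduces to an integral test.

**Corollary 1 (One parameter).** *If $d=1$ and $\delta_\pi$ has bounded risk, then $\delta_\pi$ is admissible if and only if $\int dx/\{V(x)m_\pi(x)\}$ diverges at both ends of $\mathcal X$.*

Indeed, by Cauchy–Schwarz, the least energy needed to pass from $1$ to $0$ across an interval is the reciprocal of the integral of $1/(Vm_\pi)$ over that interval.

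### 3.2 Estimators with Bounded Risk

The hypothesis of Theorem 1 can be checked without computing a risk. Let
$$
J(\eta,\eta')=L(\eta,\eta')+L(\eta',\eta)=(\eta-\eta')\cdot\{\mu(\eta)-\mu(\eta')\}.
$$

**Theorem 2 (Bounded risk).** *A generalized Bayes estimator $\delta_\pi$ has bounded risk if and only if $\sup_{x}J(\delta_\pi(x),\hat\theta(x))<\infty$.*

In the normal model this is Brown's condition that $\delta_\pi(x)-x$ be bounded. In general, monotonicity of $\delta_\pi$ controls the natural parameter, but a further argument is needed to control its mean $\mu(\delta_\pi)$. The proof is in Appendix C.

### 3.3 A Poincaré Inequality for All Tilts

To use recurrence, we must turn a test function on the sample space into a function of the parameter. Fix $r=1/20$, and let
$$
B(x)=\{y:\|y-x\|_x\le r\},\qquad W_\theta(x)=1+|\hat\theta(x)-\theta|_x^2 .
$$

**Theorem 3 (Weighted Poincaré inequality).** *There is a constant $C$, depending only on $d$, with the following property. If $j$ is a test function and $f(\theta)$ is its Lebesgue average over $B(\mu(\theta))$, then for every $\theta\in\Theta$,*
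$$
\mathbb E_\theta\big[\{j(X)-f(\theta)\}^2\,W_\theta(X)\big]\le C\,\mathbb E_\theta\big[|\nabla j(X)|_X^2\,W_\theta(X)\big].
$$

The gradient here is measured by $V(X)$, which may be far smaller than the covariance of $P_\theta$. The result therefore does not follow from the usual Poincaré inequality for log-concave laws. The weight $W_\theta$ is chosen because bounded risk controls its posterior expectation. The proof is in Appendix B.

## 4 Assessing the Jeffreys Estimator

We now apply the criterion to the Jeffreys prior $\pi_J(d\theta)=\det\{\nabla^2\Lambda(\theta)\}^{1/2}d\theta$. The Fisher manifold is $\mathcal X$ with the metric $V^{-1}$. It is *parabolic* if its Brownian motion is recurrent, that is, if $m=(\det V)^{-1/2}$ satisfies (2).

**Corollary 2 (Jeffreys estimator).** *The marginal of $\pi_J$ is finite, and $\delta_{\pi_J}$ has bounded risk. This estimator is admissible if and only if the Fisher manifold is parabolic.*

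The proof is in Appendix E. For a one-parameter family, (A3) below shows that both ends of $\mathcal X$ are at infinite Fisher distance. The Fisher manifold of $d$ independent one-parameter families is thus isometric to Euclidean $\mathbb R^d$. Hence **the Jeffreys estimator for $d$ independent one-parameter log-concave families is admissible if and only if $d\le2$**, even when the families have different forms.

Without independence, dimension alone does not determine the answer. For a normal sample of size at least three with unknown mean and variance, the Fisher manifold is a hyperbolic plane, so the Jeffreys estimator is inadmissible with only two parameters.

The shape of the support also matters. The tilts of the uniform law on a square form a product family, so the estimator is admissible. For the unit disc, write $\Lambda(\theta)=\phi(s)$ with $s=|\theta|$. The Fisher metric in polar coordinates is $\phi''ds^2+s\phi'd\alpha^2$, which is parabolic exactly when $\int^\infty\{\phi''/(s\phi')\}^{1/2}ds=\infty$ (Grigor'yan, 1999). Here $\phi'$ and $\phi''$ are the mean and variance of the density proportional to $e^{su}\sqrt{1-u^2}$. Thus $\phi'\to1$ and $\phi''=O(s^{-2})$, the integral converges, and the estimator is inadmissible.

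## 5 Discussion

We have characterized the admissible estimators with bounded risk in all log-concave exponential families. The family enters the criterion through its variance function, and the prior enters through its marginal density.

Several questions remain. Our results do not cover unbounded risk or discrete families, and they concern the loss (1) rather than squared error for the mean. We also do not know whether the Fisher manifold of a log-concave family can be parabolic when $d\ge3$. If it cannot, then Corollary 2 would give Stein's phenomenon in every such family.

## Appendix A: Geometry of Log-Concave Families

### Assumptions and notation

Positive constants $c$ and $C$ may change between lines. In Appendices A, B and E they depend only on $d$. In Appendices C and D they may also depend on the bounds assumed for the estimator. We write $u\asymp v$ if $cv\le u\le Cv$, and $|\cdot|$ for the Euclidean norm.

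To *standardize at* $x_0=\mu(\theta_0)$ means to use the coordinates $V(x_0)^{-1/2}(x-x_0)$ and $V(x_0)^{1/2}(\theta-\theta_0)$. We then replace $h$ by the density $p$ of $P_{\theta_0}$ in these coordinates. This preserves the loss and the Fisher norms. Afterwards $p$ has mean zero and identity covariance, and both $\Lambda$ and $I$ are nonnegative and vanish at the origin.

We use three published facts.

**(A1)** A log-concave density $p$ with mean zero and identity covariance satisfies $p(x)\ge c$ for $|x|\le1/9$, and $p(x)\le Ce^{-c|x|}$ everywhere (Lovász and Vempala, 2007, Theorem 5.14; Kim and Samworth, 2016, Theorem 2).

**(A2)** A centered real log-concave variable satisfies $|\mathbb EZ^3|\le2(\mathbb EZ^2)^{3/2}$ (Bubeck and Eldan, 2019). Hence $\Lambda$ and $I$ are self-concordant: their third derivatives, as trilinear forms, have norm at most $2$ with respect to their Hessians (Nesterov and Nemirovskii, 1994, Chapter 2 and Appendix 1).

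**(A3)** If $s=\|y-x\|_x<1$, then $y\in\mathcal X$ and $(1-s)^2V(x)\preceq V(y)\preceq(1-s)^{-2}V(x)$ (Nesterov and Nemirovskii, 1994, Theorem 2.1.1).

Let $\phi$ be the restriction of $\Lambda$ or $I$ to a line. By (A2), the derivative of $(\phi'')^{-1/2}$ is at most one in absolute value. Therefore
$$
\phi''(t)\ge\frac{\phi''(0)}{\{1+t\sqrt{\phi''(0)}\}^2},\qquad t\ge0 .
\tag{3}
$$
Let $\omega(t)=t-\log(1+t)$. Integrating (3) from either end of the segment between $\theta$ and $\eta$ gives
$$
L(\theta,\eta)\ge\omega\big(|\theta-\eta|_{\mu(\eta)}\big),\qquad
L(\theta,\eta)\ge\log\big(1+|\theta-\eta|_{\mu(\theta)}\big)-1 .
\tag{4}
$$

By Cauchy–Schwarz, the segment from $\eta$ to $\eta'$ has Fisher length at most $J(\eta,\eta')^{1/2}$. The same is true of the segment from $\mu(\eta)$ to $\mu(\eta')$. Thus (A2) gives:

**(A4)** The Hessians of $\Lambda$ along the first segment, and those of $I$ along the second, vary by a factor of at most $\exp\{2J(\eta,\eta')^{1/2}\}$. Consequently, a bound on $J(\eta,\hat\theta(x))$ is equivalent to a bound on $|\eta-\hat\theta(x)|_x+\|\mu(\eta)-x\|_x$.

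Finally, put $I_\theta(x)=L(\theta,\hat\theta(x))$, which becomes $I$ when we standardize at $\mu(\theta)$. By (4),
$$
|\nabla I_\theta(x)|_x=|\hat\theta(x)-\theta|_x\le2\{1+I_\theta(x)\}.
\tag{5}
$$
In standardized coordinates, (A1) bounds $\Lambda$ near zero, so
$$
I(x)\ge c|x|-C .
\tag{6}
$$
Also $I=\infty$ outside $\mathcal X$, since supporting hyperplanes of $\mathcal X$ have probability zero. The sublevel sets of $I_\theta$ are therefore compact subsets of $\mathcal X$.

### Two uniform estimates

The first lemma is a version along rays of the moment bounds for Cramér transforms studied by Brazitikos et al. (2024). Integrands are taken to be zero outside $\mathcal X$.

**Lemma 1 (Moments along rays).** *In standardized coordinates, every unit vector $e$ satisfies*
$$
\int_0^\infty p(se)\{1+I(se)\}^2(1+s)^{d-1}ds\le C .
$$
*In particular, $\mathbb E_\theta I_\theta(X)\le C$ for every $\theta$.*

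*Proof.* Let $x\in\mathcal X$ and $0<\sigma<1$. By log-concavity and (A1), $p\ge c\min\{1,p(x)\}$ on the ball with center $\sigma x$ and radius $(1-\sigma)r$. Every half-space whose boundary passes through $\sigma x$ contains half of this ball. Markov's inequality for $e^{\eta\cdot X}$ then gives
$$
I(\sigma x)\le C+d\log\frac1{1-\sigma}+\log^+\frac1{p(x)} .
$$
For large $\tau$, define $s_\tau$ by $I(s_\tau e)=\tau$, and take $1-\sigma=e^{-\tau/(2d)}$. Since $I$ increases along the ray, the display shows that $p(se)\le Ce^{-\tau/2}$ for $s\ge s_\tau/\sigma$. Using the upper bound in (A1),
$$
\int_{s_\tau}^\infty p(se)\,ds\le C(\sigma^{-1}-1)s_\tau e^{-cs_\tau}+C\int_0^\infty\min(e^{-\tau/2},e^{-cs})\,ds\le Ce^{-c\tau}.
$$
Hence $\int p(se)\{1+I(se)\}^4ds\le C$. The first assertion follows from Cauchy–Schwarz and (A1), and the second from polar integration. ∎

**Lemma 2 (Covariance of a tilt).** *In standardized coordinates, $V(x)\preceq C\{1+I(x)\}^2\,\mathrm{Id}$.*

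*Proof.* Let $Z=\xi\cdot X$ with $|\xi|=1$. By (A1), $\mathbb E_0e^{c|Z|}\le C$. Since $\mathrm{KL}(P_{\hat\theta(x)}\|P_0)=I(x)$, the entropy inequality gives $\mathbb E_{\hat\theta(x)}|Z|\le C\{1+I(x)\}$. Under $P_{\hat\theta(x)}$, the variable $Z$ is log-concave with standard deviation $|\xi|_x$. Its density is at most $C/|\xi|_x$ by (A1), so $\mathbb E_{\hat\theta(x)}|Z|\ge c|\xi|_x$. ∎

## Appendix B: The Weighted Poincaré Inequality

*Proof of Theorem 3.* Standardize at $\mu(\theta)$, and write $W=W_0$ and $B=B(0)$. We reduce the result to a one-dimensional Hardy inequality (compare Muckenhoupt, 1972).

*Control of radial tails.* Fix a unit vector $e$, and put
$$
q(t)=W(te)\,p(te)\,t^{d-1},\qquad T(t)=\int_t^\infty q(s)\,ds .
$$
We claim that
$$
T(t)\le C\,q(t)/\|e\|_{te}\qquad\text{whenever }t\ge r/2\text{ and }te\in\mathcal X .
\tag{7}
$$
Let $y=te$, $\eta=\hat\theta(y)$, and $x=y+se\in\mathcal X$ with $s\ge0$. We compare the three factors of $q$ at $x$ and at $y$.

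Since $I$ increases along the ray, $\eta\cdot e\ge0$. Therefore
$$
\frac{p(x)}{p(y)}=e^{-s\eta\cdot e}\,\frac{p_\eta(x)}{p_\eta(y)}\le\frac{p_\eta(x)}{p_\eta(y)} .
$$
Next, (3) gives $t\|e\|_y\ge t/(1+t)\ge c$, so $(t+s)/t\le C(1+s\|e\|_y)$. Finally, (5) and Lemma 2, standardized at $y$, give
$$
|\hat\theta(x)|_x\le|\hat\theta(x)-\eta|_x+|\eta|_x\le C\{1+I_\eta(x)\}(1+|\eta|_y).
$$
Thus $W(x)\le CW(y)\{1+I_\eta(x)\}^2$. Combining these bounds,
$$
\frac{T(t)}{q(t)}\le C\int_0^\infty\frac{p_\eta(y+se)}{p_\eta(y)}\{1+I_\eta(y+se)\}^2(1+s\|e\|_y)^{d-1}ds .
$$
When we standardize at $y$, the vector $e$ has length $\|e\|_y$. Lemma 1 and (A1) now prove (7).

*The Hardy inequality.* Let $u$ be bounded, Lipschitz, and zero on $\{|x|\le r/2\}$. Along the ray, $|u'|\le|\nabla u|_{te}\|e\|_{te}$. Integration by parts and (7) yield
$$
\int u^2q\,dt=2\int uu'T\,dt\le C\Big(\int u^2q\,dt\Big)^{1/2}\Big(\int|\nabla u|_{te}^2\,q\,dt\Big)^{1/2}.
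$$
The left side is finite. We may cancel a factor and integrate over $e$ to obtain
$$
\int u^2Wp\le C\int|\nabla u|_x^2\,Wp .
\tag{8}
$$

*The central ball.* On $B$, (A1) and (A3) give $p\asymp1$, $W\asymp1$ and $|\cdot|_x\asymp|\cdot|$. The Euclidean Poincaré inequality therefore gives
$$
\int_B\{j-f(0)\}^2Wp\le C\int_B|\nabla j|_x^2\,Wp .
$$
Choose a smooth cutoff $\chi$, supported in $B$ and equal to one on $\{|x|\le r/2\}$. Apply (8) to $u=(1-\chi)\{j-f(0)\}$. The last display controls both the term containing $\nabla\chi$ and the remaining piece $\chi\{j-f(0)\}$. ∎

## Appendix C: Estimators with Bounded Risk

Limits of priors may place mass on $\partial\Theta$, so we temporarily enlarge the class of estimators. A *Laplace rule* is an estimator of the form
$$
\delta=\nabla\psi,\qquad \psi(x)=\log\int_{\overline\Theta}e^{\theta\cdot x}\rho(d\theta),
$$
where $\psi$ is finite on $\mathcal X$ and $\nabla\psi(\mathcal X)\subset\Theta$. We put $m=he^\psi$, and write $\mathbb E[\,\cdot\mid x]$ for expectation under $e^{\theta\cdot x-\psi(x)}\rho(d\theta)$. Taking $\rho=e^{-\Lambda}\pi$ recovers $\delta_\pi$, its marginal, and its posterior. Standardization preserves this class.

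**Lemma 3 (Local bounds).** *Let $\delta$ be a Laplace rule with $R(\theta_0,\delta)\le M$, and standardize at $\mu(\theta_0)$. Then $|\delta(x)|\le C$ and $m(x)\asymp m(0)$ for $|x|\le r$. Moreover, $\mathbb E[e^{\kappa|\theta|}\mid0]\le C$ with $\kappa=r/\sqrt d$.*

*Proof.* By (4), $\mathbb E_0\log\{1+|\delta(X)|\}\le M+1$. Let $|x|\le r$ and $\delta(x)\ne0$. Consider the ball of radius $r/4$ centered at $x+(r/2)\delta(x)/|\delta(x)|$. By (A1) it has probability at least $c$, so it contains a point $y$ with $|\delta(y)|\le C$. Convexity of $\psi$ gives
$$
(r/4)\,|\delta(x)|\le\delta(x)\cdot(y-x)\le\delta(y)\cdot(y-x)\le Cr .
$$
Hence $|\psi(x)-\psi(0)|\le C$ for $|x|\le r$, and (A1) gives the assertion about $m$. The last assertion follows from $\mathbb E[e^{\theta\cdot x}\mid0]=e^{\psi(x)-\psi(0)}$, applied at the points $\pm r$ on each coordinate axis. ∎

**Lemma 4 (Global bounds).** *If a Laplace rule $\delta$ has risk at most $M$ on $\Theta$, then for every $x\in\mathcal X$,*
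$$
|\delta(x)-\hat\theta(x)|_x+\|\mu(\delta(x))-x\|_x\le C,\qquad \mathbb E[W_\theta(x)\mid x]\le C .
$$

*Proof.* Lemma 3, applied at every point, bounds $\mathbb E[W_\theta(x)\mid x]$ and gives $|\delta(x)-\hat\theta(x)|_x\le C_1$. Standardize at $x$, and put $a=\mu(\delta(0))$ and $A=|a|$. It remains to bound $A$, and we may assume $A\ge1$.

*Concentration of the posterior in the direction $a$.* For $0\le t\le1$, define
$$
\phi(t)=I(ta),\qquad G(t)=\phi'(1)-\phi'(t),\qquad g(t)=a\cdot\{\delta(ta)-\delta(0)\}.
$$
Here $\phi'(1)=a\cdot\delta(0)$, and $g$ is nonnegative and nondecreasing by convexity of $\psi$. The bound at the point $ta$ gives
$$
0\le g(t)\le-G(t)+C_1\sqrt{\phi''(t)} .
$$
Since $G'=-\phi''$, it follows that $(1/G)'\ge C_1^{-2}$, and so $G(t)\le C_1^2/t$. In particular $\int_{1/4}^{1/2}\phi''\le4C_1^2$. Thus $\phi''(t)\le16C_1^2$ at some $t\in[1/4,1/2]$, and hence $g\le4C_1^2$ on $[0,1/4]$.

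Let $Z=a\cdot\{\theta-\delta(0)\}$. Then
$$
\mathbb E[Z\mid0]=0,\qqu\log\mathbb E[e^{Z/4}\mid0]=\int_0^{1/4}g\le C_1^2 ,
$$
so $\mathbb E[|Z|\mid0]\le C$.

*Transfer to a neighborhood.* Let $|y|\le\kappa/4$. Lemma 3, Cauchy–Schwarz and $|Z|\le A|\theta-\delta(0)|$ give
$$
|a\cdot\{\delta(y)-\delta(0)\}|\le C\,\mathbb E[|Z|e^{\theta\cdot y}\mid0]
\le C\,\mathbb E[|Z|\mid0]^{1/2}\,\mathbb E[|Z|e^{2\theta\cdot y}\mid0]^{1/2}\le C\sqrt A .
$$

*A lower bound on the risk.* Since $\phi''(0)=A^2$, (3) implies $G(s)\ge A/(1+sA)-1$. Taking $t=A^{-1/2}$ in Fenchel's inequality,
$$
\Lambda(\delta(y))\ge t\,a\cdot\delta(y)-\phi(t)\ge\int_0^tG(s)\,ds-C\ge\tfrac12\log A-C .
$$
On the other hand, $I\ge0$ gives $\Lambda(\delta(y))\le\delta(y)\cdot\mu(\delta(y))\le C|\mu(\delta(y))|$. By (6),
$$
L(0,\delta(y))=I(\mu(\delta(y)))\ge c\log A-C .
$$
This holds on a ball of probability at least $c$. Since $R(0,\delta)\le M$, we conclude that $A\le C$. ∎

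*Proof of Theorem 2.* Necessity follows from Lemma 4. Conversely, suppose that $J(\delta(x),\hat\theta(x))\le C$, and write $a=\mu(\delta(x))$. By (1),
$$
L(\theta,\delta(x))=I_\theta(x)+L(\hat\theta(x),\delta(x))+\{\hat\theta(x)-\theta\}\cdot(a-x).
$$
By (A4) and (5), this is at most $C\{1+I_\theta(x)\}$. Lemma 1 bounds its expectation. ∎

## Appendix D: Admissibility and Recurrence

### D.1 Approximation by Bayes estimators

The next lemma is the form we need of the complete class theorem and of the condition of Stein (1955) and Farrell (1968).

**Lemma 5 (Bayes approximation).** *Let $\delta_0$ have bounded risk.*

*(i) There is a Laplace rule $\delta$ with $R(\cdot,\delta)\le R(\cdot,\delta_0)$.*

*(ii) If $\delta_0$ is admissible, then for every $\theta_0\in\Theta$ and $\varepsilon>0$ there is a finitely supported prior $\nu$ with $\nu(\{\theta_0\})=1$ and*
$$
\int\{R(\theta,\delta_0)-R(\theta,\delta_\nu)\}\,\nu(d\theta)<\varepsilon .
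$$

*Proof.* We first note that $R(\cdot,\delta_0)$ is continuous. By (1) and (6), the quantities $1+L(\theta,\eta)$ for different $\theta$ in a compact set are comparable, uniformly in $\eta$. Also, $p_\theta$ is locally dominated by a multiple of a finite sum of members of the family. Dominated convergence therefore applies.

*A finite problem.* Fix $\varepsilon\ge0$, and let $b(\theta)=R(\theta,\delta_0)-\varepsilon1\{\theta=\theta_0\}$. Choose increasing finite sets $S_n\ni\theta_0$ with dense union $S$. For a probability measure $\nu$ on $S_n$, put
$$
\beta(\nu)=\int\{R(\theta,\delta_\nu)-b(\theta)\}\,\nu(d\theta).
$$
The estimator $\delta_\nu$ minimizes the integrated risk, and its values lie in the convex hull of $S_n$. Thus $\beta$ is continuous and has a maximizer $\nu_n$.

Fix $\theta\in S_n$, and let $\nu^t$ be the mixture of $\nu_n$ with weight $1-t$ and the point mass at $\theta$ with weight $t$. Then
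$$
\beta(\nu_n)\ge\beta(\nu^t)\ge(1-t)\beta(\nu_n)+t\{R(\theta,\delta_{\nu^t})-b(\theta)\}.
$$
Rearranging and letting $t\downarrow0$ gives $R(\theta,\delta_{\nu_n})\le b(\theta)+\beta(\nu_n)$.

*Passage to the limit.* Suppose that $\beta(\nu_n)\le0$ for all $n$, and write $\delta_{\nu_n}=\nabla\psi_n$. By Lemma 3, these gradients are eventually bounded on each ellipsoid $B(\mu(\theta))$ with $\theta\in S$. The interiors of these ellipsoids cover $\mathcal X$. Normalize $\psi_n$ to vanish at a fixed point. The Laplace transforms $e^{\psi_n}$ are then locally uniformly bounded, which gives tightness and uniform integrability of the representing measures. Along a subsequence, $\nabla\psi_n\to\nabla\psi$ pointwise, where $e^\psi$ is the Laplace transform of a measure $\rho$ on $\overline\Theta$.

Set $L(\theta,\cdot)=\infty$ on $\partial\Theta$. This extension is lower semicontinuous, because the sublevel sets of $L(\theta,\cdot)$ are compact in $\Theta$. Fatou's lemma gives $R(\theta,\nabla\psi)\le b(\theta)$ on $S$, so $\nabla\psi\in\Theta$ almost everywhere. If $\nabla\psi(x)$ belonged to $\partial\Theta$ for one $x$, then $\rho$ would be carried by a supporting hyperplane of $\Theta$, and this would happen for every $x$. Hence $\delta=\nabla\psi$ is a Laplace rule. By Fatou's lemma in $\theta$ and continuity of $R(\cdot,\delta_0)$, we have $R(\cdot,\delta)\le b$ throughout $\Theta$.

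*Conclusion.* When $\varepsilon=0$ we always have $\beta(\nu_n)\le0$, which proves (i). When $\varepsilon>0$ and $\delta_0$ is admissible, we must have $\beta(\nu_n)>0$ for some $n$. Then
$$
0\le\int\{R(\theta,\delta_0)-R(\theta,\delta_{\nu_n})\}\,\nu_n(d\theta)<\varepsilon\,\nu_n(\{\theta_0\}).
$$
Dividing by $\nu_n(\{\theta_0\})$ proves (ii). ∎

### D.2 Mass on the boundary

**Lemma 6 (No boundary mass).** *If a Laplace rule has a recurrent $m$, then $\rho(\partial\Theta)=0$. Hence it is the generalized Bayes estimator for $\pi=e^\Lambda\rho$, and $m=m_\pi$.*

*Proof.* Let $\theta\in\partial\Theta$, and choose a unit vector $e$ with $\eta\cdot e\le\theta\cdot e$ for all $\eta\in\Theta$. We claim that $h_\theta(x)=e^{\theta\cdot x}h(x)$ is nondecreasing in the direction $e$. Otherwise, the closed convex function $-\log h$ has an affine minorant with slope $\xi$ satisfying $\xi\cdot e>\theta\cdot e$. Then $e^{\xi\cdot x}h(x)$ is bounded. For $\eta\in\Theta$ and $0<\sigma<1$, it follows that $h_{\sigma\xi+(1-\sigma)\eta}$ is at most a multiple of the integrable function $h_\eta^{1-\sigma}$. Thus $\sigma\xi+(1-\sigma)\eta\in\Theta$, which is impossible for $\sigma$ near one.

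In particular, for $x\in\mathcal X$ the whole ray $x+te$ lies in $\mathcal X$, and
$$
\int_0^\infty\|e\|_{x+te}^2\,dt=\lim_{t\to\infty}\{\hat\theta(x+te)-\hat\theta(x)\}\cdot e\le|\theta-\hat\theta(x)| .
$$
Fix a closed ball $K\subset\mathcal X$ and a test function $j\ge1$ on $K$. Along each such ray from $K$, the function $j$ falls from at least one to zero. By Cauchy–Schwarz and the claim,
$$
h_\theta(x)\le|\theta-\hat\theta(x)|\int_0^\infty|\nabla j(x+te)|_{x+te}^2\,h_\theta(x+te)\,dt .
$$
Integrate over the central section of $K$ orthogonal to $e$. This gives
$$
\int|\nabla j|_x^2\,h_\theta\ge\gamma(\theta):=c_K\,\frac{\min_Kh_\theta}{\max_K|\theta-\hat\theta|}>0,
$$
where $c_K$ is the volume of the section. Therefore $\mathcal E_m(j)\ge\int_{\partial\Theta}\gamma\,d\rho$ for every such $j$. Recurrence forces $\rho(\partial\Theta)=0$. ∎

### D.3 Recurrence implies admissibility

*Proof of sufficiency in Theorem 1.* Let $\delta=\delta_\pi$ have bounded risk, and let $m=m_\pi$ be recurrent. By Lemma 5(i), it suffices to show that a Laplace rule $\delta'$ with $R(\cdot,\delta')\le R(\cdot,\delta)$ equals $\delta$ almost everywhere.

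*The risk difference.* Put $v=\mu(\delta')-\mu(\delta)$. Lemma 4 applies to both estimators. Together with (A4), it gives
$$
\|v(x)\|_x\le C,\qquad L(\delta(x),\delta'(x))\ge c_1\|v(x)\|_x^2 .
$$
By (1), $L(\theta,\delta)-L(\theta,\delta')=(\theta-\delta)\cdot v-L(\delta,\delta')$. Hence, for all $\theta$,
$$
c_1\,\mathbb E_\theta\|v(X)\|_X^2\le\mathbb E_\theta[\{\theta-\delta(X)\}\cdot v(X)] .
\tag{9}
$$

*Reweighting the prior.* Let $j$ be a test function, and define $f$ as in Theorem 3. Following the method of Blyth (1951), in the form used by Brown and Hwang (1982) and Eaton (2001), we integrate against $f^2\pi$. This measure is finite, since $f$ is bounded, it has compact support by (A3), and $\pi$ is finite on compact sets. Fubini's theorem applies by (5) and Lemma 1, so (9) gives
$$
c_1\int m\,\|v\|_x^2\,\mathbb E[f^2\mid x]\,dx\le\int m\,\mathbb E[f^2(\theta-\delta)\mid x]\cdot v\,dx .
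\tag{10}
$$
Write $f^2=j^2+2f(f-j)-(f-j)^2$, where $j=j(x)$. The first term contributes nothing, because $\mathbb E[\theta-\delta\mid x]=0$. Lemma 4 gives $|\theta-\delta(x)|_x^2\le CW_\theta(x)$. Using Cauchy–Schwarz and the bound on $v$,
$$
\mathbb E[f^2(\theta-\delta)\mid x]\cdot v\le\frac{c_1}2\|v\|_x^2\,\mathbb E[f^2\mid x]+C\,\mathbb E[(f-j)^2W_\theta\mid x].
$$

*Comparison with the energy.* Substitute this into (10) and absorb the first term. Theorem 3 and then Lemma 4 give
$$
\begin{aligned}
\int f(\theta)^2\,\mathbb E_\theta\|v\|_X^2\,\pi(d\theta)
&\le C\int\mathbb E_\theta\big[\{j(X)-f(\theta)\}^2W_\theta(X)\big]\,\pi(d\theta)\\
&\le C\int m(x)\,|\nabla j(x)|_x^2\,\mathbb E[W_\theta(x)\mid x]\,dx\\
&\le C\,\mathcal E_m(j).
\end{aligned}
$$
Choose a compact $S\subset\Theta$ with $\pi(S)>0$, and let $K=\bigcup_{\theta\in S}B(\mu(\theta))$. If $j\ge1$ on the compact set $K$, then $f\ge1$ on $S$. Recurrence now gives $\int_S\mathbb E_\theta\|v\|_X^2\,d\pi=0$. Every $p_\theta$ is positive on $\mathcal X$, so $v=0$ almost everywhere. ∎

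### D.4 Admissibility implies recurrence

*Proof of necessity in Theorem 1.* Let $\delta$ be admissible with bounded risk. By Lemma 5(i), some Laplace rule has the same risk. The two agree almost everywhere, since otherwise averaging their means would strictly reduce the risk. We may thus take $\delta=\nabla\psi$, and by Lemma 6 it remains to show that $m=he^\psi$ is recurrent.

*A function with small risk energy.* Fix $\theta_0$, and take $\nu$ from Lemma 5(ii). As in Brown (1971), consider the ratio $w=m_\nu/m$. It is smooth and positive, with
$$
\int mw<\infty,\qquad w\ge p_{\theta_0}/m,\qquad \nabla\log w=\delta_\nu-\delta .
$$
The integrated risk difference in Lemma 5(ii) equals $\int m_\nu L(\delta_\nu,\delta)$. Put $g(x)=|\nabla\log w(x)|_x$. By (4), Lemma 4 and (A4),
$$
\int mw\min(g,g^2)\,dx\le C\varepsilon .
\tag{11}
$$
The integrand is only linear in $g$ when $g$ is large, so we must smooth $w$ to obtain a small quadratic energy.

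*Local averaging.* Let $\langle F\rangle_x$ be the average of $F$ over $B(x)$. Choose a smooth $k\ge0$ supported in $[0,r^2)$ such that
$$
K(x,y)=k(\|y-x\|_x^2)\det V(x)^{-1/2}
$$
integrates to one in $y$. Define $\bar j(x)=\int K(x,y)\sqrt{w(y)}\,dy$.

In coordinates standardized at $x$, (A2) bounds $\nabla_xK(x,\cdot)$ by $C1_{B(x)}$. This gradient also integrates to zero. With $\bar w=\langle w\rangle_x$, we obtain
$$
|\nabla\bar j(x)|_x\le C\big\langle|\sqrt w-\sqrt{\bar w}|\big\rangle_x .
$$
Let $b=\langle w\min(g,g^2)\rangle_x$ and $Y=\langle|w-\bar w|\rangle_x$. Apply the $L^1$ Poincaré inequality on a ball, use (A3), and split according to whether $g\le1$. This gives
$$
Y\le C\langle wg\rangle_x\le C(\sqrt{\bar wb}+b).
$$
Considering the cases $b\le\bar w$ and $b>\bar w$ separately,
$$
\big\langle|\sqrt w-\sqrt{\bar w}|\big\rangle_x\le\min(Y/\sqrt{\bar w},\sqrt Y)\le C\sqrt b .
$$

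If $y\in B(x)$, then Lemma 3 and (A3) give $m(x)\asymp m(y)$, $\operatorname{vol}B(x)\asymp\operatorname{vol}B(y)$, and $\|x-y\|_y\le2r$. By Fubini's theorem, $\int m\langle F\rangle_x\,dx\le C\int mF$ for every $F\ge0$. Consequently, (11) implies
$$
\mathcal E_m(\bar j)\le C\varepsilon,\qquad \int m\bar j^2\le C\int mw<\infty .
$$
On any fixed compact set, the bound $w\ge p_{\theta_0}/m$ gives a positive lower bound for $\bar j$ that does not depend on $\varepsilon$.

*Compact support.* Let
$$
\chi_N=\min\big[1,\{2-N^{-1}\log(1+I_{\theta_0})\}_+\big].
$$
This function has compact support, and it equals one on any given compact set for large $N$. By (5), $|\nabla\chi_N|_x\le2/N$. Hence
$$
\mathcal E_m(\chi_N\bar j)\le2\,\mathcal E_m(\bar j)+8N^{-2}\int m\bar j^2 .
$$
Letting $N\to\infty$ and then $\varepsilon\to0$ proves (2). ∎

## Appendix E: The Jeffreys Estimator

*Proof of Corollary 2.* The Jeffreys prior is invariant under standardization. Standardize at an arbitrary $x\in\mathcal X$, and let $U^*$ be the Legendre transform of $U=-\log p$. By (A1), $U^*(\theta)\ge r|\theta|-C$ everywhere, and $U^*\le C$ on a ball $\{|\theta|\le c_0\}\subset\Theta$.

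*The posterior.* Applying (A1) to $P_\theta$ gives
$$
e^{U^*(\theta)-\Lambda(\theta)}=\sup_yp_\theta(y)\asymp\det\{\nabla^2\Lambda(\theta)\}^{-1/2}.
$$
Therefore
$$
p_\theta(0)\det\{\nabla^2\Lambda(\theta)\}^{1/2}\asymp e^{-U^*(\theta)}\qquad\text{on }\Theta .
$$
It follows that $m_{\pi_J}(0)\asymp1$, that $\delta=\delta_{\pi_J}$ satisfies $|\delta(0)|\le C$, and that $\mathbb E[U^*(\theta)\mid0]\le C$.

*Bounded risk.* The posterior dominates $c_1$ times the uniform law on $\{|\theta|\le c_0\}$, for some $0<c_1\le1/2$ depending only on $d$. Hence $\delta(0)=(1-c_1)\eta$, where $\eta$ is the mean of the remaining normalized measure. Jensen's inequality gives $U^*(\eta)\le C$.

Put $\sigma=1-c_1/2$. If $|\zeta|\le c_0c_1/2$, then $\delta(0)+\zeta=\sigma\theta'$, where $\theta'$ is a convex combination of $\eta$ and $2\zeta/c_1$. Thus $U^*(\theta')\le C$. Fenchel's inequality and (A1) give
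$$
0\le\Lambda(\delta(0)+\zeta)\le\sigma U^*(\theta')+\log\int e^{-(1-\sigma)U(y)}dy\le C .
$$
Convexity of $\Lambda$ now yields $|\mu(\delta(0))|\le C$. Since $x$ was arbitrary, $J(\delta(x),\hat\theta(x))\le C$ on $\mathcal X$, and Theorem 2 shows that the risk is bounded.

*Recurrence.* In the original coordinates, the estimate $m_{\pi_J}(0)\asymp1$ reads $m_{\pi_J}(x)\asymp\det V(x)^{-1/2}$. Thus $m_{\pi_J}$ is recurrent exactly when the Fisher manifold is parabolic. Since $\delta_\pi$ determines $m_\pi$ up to a constant factor, Theorem 1 completes the proof. ∎
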